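\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\EE}{\mathbb E}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sens}{sens}

\title{The Depth of Agreement in Noisy Quantum Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Aharonov and Ben-Or asked in 1997 whether quantum circuits, like classical
ones, can be made fault-tolerant at the price of a constant factor in depth.
We show that in their model, where every operation is noisy and each output
bit is read from its own block, this is impossible in general. Some circuits
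of constant depth and size $s$ need depth $\Omega(\log(s/\varepsilon))$ to be
simulated with error $\varepsilon$, whatever the code, the width and the
connectivity. The reason is that a noisy circuit of depth $D$ cannot make two
blocks agree on a random bit with error below $2^{-O(D)}$. The same argument
shows that preparing a code state against $t$ faults takes depth $\Omega(t)$.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%
Classical fault tolerance costs very little time. If each wire of a Boolean
circuit is replaced by a bundle of wires, and the bundles are restored after
each gate, the circuit withstands a constant rate of noise and is only a
constant factor deeper~\cite{vN,DO,Pip}. The threshold theorem gives quantum
circuits the same protection, but its original proofs multiply the depth by a
polylogarithmic factor. Aharonov and Ben-Or left open whether this factor can be
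made constant~\cite[Section~6]{AB}, and the question was raised again by Anshu,
Breuckmann and Nguyen~\cite{ABN}.

We work in the setting of~\cite{AB}. A circuit maps classical inputs to
distributions over classical outputs. Its fault-tolerant version receives many
copies of each input bit, and delivers one block of wires for each output bit.
Fresh qubits are available at any time. There is no noiseless classical
computer on the side, so any processing of syndromes is part of the noisy
circuit.

We answer the question in the negative. There are three main results:
\begin{itemize}
\item
  At the output of a noisy circuit of depth $D$, the last layer of noise
  accounts for a fraction at least $2^{-O(D)}$ of the variance of
  \emph{every} measurement (Theorem~\ref{thm:main}). The bound does not depend
  on the number of qubits.
\item
  Simulating the measurement of $s$ Bell pairs with error $\varepsilon$ takes
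  depth $\Omega(\log(s/\varepsilon))$, for blocks of any size and arbitrary
  decoders, and this is tight (Theorem~\ref{thm:sampling},
  Proposition~\ref{prop:tight}). There is also a relation, solved with certainty
  in constant quantum depth, that needs logarithmic depth under noise unless the
  blocks are polynomially large (Theorem~\ref{thm:relation}). Classical circuits
  have no such relation.
\item
  For every stabilizer code and every decoder, the logical error rate at step
  $D$ of a circuit started from a product state is at least $2^{-O(D)}$.
  With two-qubit gates, a preparation that tolerates $t$ faults has depth at
  least $t$, however many ancillas it uses (Theorem~\ref{thm:memory},
  Corollary~\ref{cor:faults}).
\end{itemize}
The cost we exhibit is additive. It rules out a constant factor valid for all
circuits. It does not rule out simulating depth $D_0$ in depth
$O(D_0+\log(s/\varepsilon))$, and it says nothing about circuits with a single
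output bit and constant error.

%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Faults and Tokens}\label{sec:tokens}
%%%%%%%%%%%%%%%%%%%%%%%%%%%
This section explains the mechanism on a small example. The proofs do not depend
on it.

Take a classical circuit of depth $D$ made of invertible linear gates on at
most $k$ bits, and feed it uniformly random inputs. Two disjoint blocks of
output wires are decoded, by arbitrary functions, into bits $a$ and $b$. We
would like $a$ and $b$ to be random, and to be equal even when a few wires are
flipped along the way.

Represent a flip by a token sitting on a wire, and put one token on an input.
The token can cross the gate in front of it, where it is replaced by at most
$k$ tokens on the outgoing wires; this does not affect the output of the
circuit. A token that has reached an output wire is removed, which changes one
output bit. If we advanced all tokens in step, there could be $k^D$ of them.
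Suppose instead that we always move a token that is closest to the outputs.
Then at most $k-1$ tokens are left waiting after each layer, and there are never
more than
\[
(k-1)D+1
\]
tokens in the circuit. Since the circuit is acyclic, they all leave in the end.

Now assume that $a=b$ whenever at most $(k-1)D+1$ wires are flipped. Removing a
token touches at most one block, so one of $a,b$ keeps its value, and then so
does the other. The input we flipped therefore has no effect on $a$. As this
holds for every input, $a$ is constant: robust agreement excludes randomness.

\paragraph{From Tokens to Variances.}
Deterministic computation is not affected by this obstacle. Quantum computation
is, because two anticommuting observables cannot both be deterministic. To
treat quantum gates and random faults, we will move observables backwards
rather than tokens forwards. Under noise of rate $p$, each waiting token costs
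a factor $1/p$, and the number $(k-1)D+1$ reappears as the exponent of $1/p$ in
our main inequality.

\paragraph{Related Work.}
The argument above is a circuit version of the chain argument of Fischer and
Lynch~\cite{FL}, by which consensus against $t$ faults takes $t+1$ rounds;
see~\cite{CMS} for randomized protocols. That two parties cannot distill a
reliable common bit from independent noisy copies is due to
Witsenhausen~\cite{Wit}; see also~\cite{MO}.

Our main inequality is of Poincar\'e type. Its proof adapts two standard tools,
the Efron--Stein inequality~\cite{ES} and the commutation of gradients with the
dynamics~\cite{BE}. The closest quantum result is that of De Palma, Marvian,
Rouz\'e and Stilck Fran\c{c}a~\cite{DMRF}, who bound variances at the output of a
noisy circuit by a worst-case Lipschitz constant. A decoded bit always has a
large Lipschitz constant, so we need a bound in terms of the sensitivity on the
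state actually produced. The estimates of~\cite{ABN} for the parent Hamiltonian
of a noisy circuit are related in spirit, and also degrade exponentially with
the depth.

Known lower bounds on the overhead of quantum fault tolerance concern space or
volume~\cite{FMS,BHT}, or assume geometric locality~\cite{BFS,NRG}. With arbitrary
connectivity, the light-cone argument~\cite{BHV} gives depth $\Omega(\log d)$
for preparing a state of a code of distance $d$; for fault-tolerant preparation
we obtain $\Omega(d)$. As for upper bounds, Nguyen and Pattison~\cite{NP}
achieve an almost logarithmic time overhead together with a constant space
overhead. A recent scheme without noiseless classical
computation~\cite[Theorem~4.9]{Fac} reaches failure probability
$e^{-\Omega(n)}$ per gadget after an initial delay of $O(n)$ steps. Our results
show that a delay of this order cannot be avoided.

%%%%%%%%%%%%%%%%%%%%%%%%
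\section{Noisy Circuits}
%%%%%%%%%%%%%%%%%%%%%%%%
Fix an arity $k\ge2$ and a noise rate $0<p\le1$. Constants hidden in $O(\cdot)$
and $\Omega(\cdot)$ may depend on both.

\subsection{The Model}

\paragraph{Layers.}
A circuit acts on $N$ qubits, called \emph{wires}. A \emph{layer} is a partition
of the wires into sets of size at most $k$, called \emph{gates}, together with
an arbitrary quantum channel on each gate. Unitaries, measurements, resets and
classical gates are thus all allowed, and there is no constraint on
connectivity. We write $\cG_\ell$ for the channel of the $\ell$-th layer, and
$\Phi^*$ for the adjoint of a channel $\Phi$.

\paragraph{Noise.}
After each layer, each wire is \emph{faulty} independently with probability $p$,
in which case it undergoes a uniformly random Pauli operator. For a wire $i$ and
a set of wires $S$, let
\[
E_i(A)=\tfrac14\!\!\sum_{P\in\{I,X,Y,Z\}}\!\!P_iAP_i,\qquad
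E_S=\prod_{i\in S}E_i,\qquad
\nabla_S=\id-E_S,\qquad
\cN_S=\prod_{i\in S}\bigl((1-p)\,\id+pE_i\bigr).
\]
These maps commute, and each is its own adjoint. We write $\cN$ for the noise on
all wires. A \emph{noisy circuit} of depth $D\ge1$ starts from a product
$\rho_0$ of one-qubit states and goes through
\[
\sigma_\ell=\cG_\ell(\rho_{\ell-1}),\qquad \rho_\ell=\cN(\sigma_\ell)\qquad(1\le\ell\le D).
\]
This noise is a special case of the noise in~\cite{AB}, so our lower bounds
apply to any scheme that tolerates the latter. Throughout the paper,
\[
K=k\,4^k\,p^{1-k},\qquad\qquad \Lambda=2K^D/p .
\]
Thus $\Lambda=2^{O(D)}$, and $\Lambda$ does not depend on $N$.

\paragraph{Readouts.}
A \emph{block} is a set of wires. A \emph{readout} $x$ on a block is a
measurement $\{M_v\}$ of that block, with finitely many real outcomes $v$,
performed without noise on $\rho_D$. It may be of any complexity, and we identify
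it with its outcome. Readouts on disjoint blocks are performed jointly, and any
real function of their outcomes is a readout on the union of the blocks. Put
$A_1=\sum_v vM_v$ and $A_2=\sum_v v^2M_v$. The \emph{sensitivity} of $x$ is
\[
\sens(x)=\tr\bigl[\sigma_D\bigl(\cN(A_2)-\cN(A_1)^2\bigr)\bigr].
\]
In a classical circuit, this is the average variance of $x$ given the state
before the last layer of noise.

\subsection{Sensitivity and Agreement}

\begin{theorem}[Sensitivity]\label{thm:main}
Every readout $x$ of a noisy circuit of depth $D$ satisfies
\[
0\le\sens(x)\le\Var(x)\le\Lambda\cdot\sens(x).
\]
\end{theorem}

We first draw two consequences. If operators $A$ and $B$ act on disjoint blocks,
then $\cN(A)$ and $\cN(B)$ commute and $\cN(AB)=\cN(A)\cN(B)$. The cross terms in
the definition of sensitivity therefore cancel, and readouts on disjoint blocks
satisfy
\begin{equation}\label{eq:add}
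\sens(x\pm y)=\sens(x)+\sens(y).
\end{equation}

\begin{corollary}[Agreement]\label{cor:agree}
If $x$ and $y$ are readouts on disjoint blocks, then
$\Var(x)\le\Lambda\cdot\EE(x-y)^2$.
\end{corollary}
\begin{proof}
By~\eqref{eq:add} and Theorem~\ref{thm:main},
$\Var(x)\le\Lambda\sens(x)\le\Lambda\sens(x-y)\le\Lambda\Var(x-y)$.
\end{proof}

\begin{corollary}[Accumulation]\label{cor:accum}
Let $f_1,\dots,f_s$ be $\{0,1\}$-valued readouts on disjoint blocks, and let
$\mu=\sum_j\EE f_j$. With probability at least $\mu/(\mu+\Lambda)$, some $f_j$
equals $1$.
\end{corollary}
\begin{proof}
Let $F=\sum_jf_j$. Then
$\Var(F)\le\Lambda\sum_j\sens(f_j)\le\Lambda\sum_j\Var(f_j)\le\Lambda\mu$.
By Cauchy--Schwarz,
$\mu^2\le\Pr[F>0]\cdot\EE F^2\le\Pr[F>0]\,(\mu^2+\Lambda\mu)$.
\end{proof}

\subsection{The Proof}
For a positive semidefinite $\tau$, let
$\langle A,B\rangle_\tau=\tr(\tau A^\dagger B)$, and let $\|\cdot\|_\tau$ be the
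associated seminorm. Note that $\|A\|_\tau^2$ is linear and monotone in $\tau$.
For a state $\tau$ and a Hermitian $A$, let
$\Var_\tau(A)=\tr(\tau A^2)-\tr(\tau A)^2$.

\begin{lemma}[Basic Facts]\label{lem:basic}
Let $\tau\ge0$ and let $S$ be a set of wires.
\begin{enumerate}
\item[(a)] $\|\Phi^*A\|_\tau\le\|A\|_{\Phi\tau}$ for every channel $\Phi$.
\item[(b)] $\tau\le4^{|S|}E_S\tau$ and $p^{|S|}E_S\cN\tau\le\cN\tau$.
\item[(c)] If $E_S\tau=\tau$, then $\|\nabla_iA\|_\tau\le\|A\|_\tau$ for $i\in S$, and
  $\|\nabla_SA\|_\tau^2\le\sum_{i\in S}\|\nabla_iA\|_\tau^2$.
\item[(d)] If $g$ is a gate of a layer $\cG$ and $i\in g$, then
  $E_g\cG E_i=E_g\cG$ and $\nabla_i\cG^*=\nabla_i\cG^*\nabla_g$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) This is the Kadison--Schwarz inequality
$\Phi^*(A)^\dagger\Phi^*(A)\le\Phi^*(A^\dagger A)$.

(b) $E_S\tau$ is an average of $4^{|S|}$ positive operators, one of which is
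$\tau$. Expanding the product defining $\cN_S$ gives
$\cN\tau\ge p^{|S|}E_S\cN_{S^c}\tau$, and $E_S\cN_{S^c}=E_S\cN$.

(c) For $i\in S$, the operator $\tau$ commutes with the Pauli operators on $i$,
so conjugation by any of them is self-adjoint for
$\langle\cdot,\cdot\rangle_\tau$. Hence the $E_i$ with $i\in S$ are commuting
orthogonal projections for this form, and such projections satisfy
$\id-\prod_iE_i\le\sum_i(\id-E_i)$.

(d) The channel on $g$ preserves the trace, so $E_g\cG$ depends only on the
partial trace of its argument over $g$. This is the first identity. Its adjoint
says that $\nabla_i\cG^*E_g=0$, which gives the second.
\end{proof}

Let $A$ be an observable measured just after the gates of layer $\ell$. We define
its \emph{influence} as
\[
\cI_\ell(A)=\sum_{g\text{ gate of layer }\ell}\|\nabla_gA\|^2_{E_g\sigma_\ell}.
\]
The term of $g$ measures how much $A$ depends on $g$, in a run where all the wires
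of $g$ have been randomized. The next lemma is the counterpart of moving a token
across one layer.

\begin{lemma}[Crossing a Layer]\label{lem:cross}
For $1\le\ell<D$, we have $\cI_\ell(\cN\cG_{\ell+1}^*A)\le K\cdot\cI_{\ell+1}(A)$.
\end{lemma}
\begin{proof}
Write $\cG=\cG_{\ell+1}$ and $B=\cG^*A$. Letters refer to
Lemma~\ref{lem:basic}. If $g$ is a gate of layer $\ell$ and $i\in g$, then
\[
\|\nabla_i\cN B\|^2_{E_g\sigma_\ell}
=\|\cN\nabla_iB\|^2_{E_g\sigma_\ell}
\le\|\nabla_iB\|^2_{E_g\rho_\ell}
\le p^{1-k}\,\|\nabla_iB\|^2_{E_i\rho_\ell}.
\]
The first inequality is (a). The second is (b) with $S=g\setminus\{i\}$ and
$\tau=E_i\sigma_\ell$. By (c), it follows that
\[
\cI_\ell(\cN B)\le p^{1-k}\sum_i\|\nabla_iB\|^2_{E_i\rho_\ell}.
\]
Now let $h$ be the gate of layer $\ell+1$ that contains $i$. By (d),
$\nabla_iB=\nabla_i\cG^*\nabla_hA$ and $E_h\cG E_i\rho_\ell=E_h\sigma_{\ell+1}$.
Applying (c), (a) and (b) in turn,
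\[
\|\nabla_iB\|^2_{E_i\rho_\ell}
\le\|\cG^*\nabla_hA\|^2_{E_i\rho_\ell}
\le\|\nabla_hA\|^2_{\cG E_i\rho_\ell}
\le4^k\,\|\nabla_hA\|^2_{E_h\sigma_{\ell+1}}.
\]
We sum over $i$, and observe that each $h$ occurs at most $k$ times.
\end{proof}

Each layer also creates some variance of its own, which an Efron--Stein
inequality controls.

\begin{lemma}[Product Channels]\label{lem:prod}
Let $\Phi=\bigotimes_g\Phi_g$ be a product of channels over a partition of the
wires. For every Hermitian $A$ and every state $\tau$,
\[
\Var_{\Phi\tau}(A)\le\Var_\tau(\Phi^*A)+\sum_g\|\nabla_gA\|^2_{\Phi\tau}.
\]
\end{lemma}
\begin{proof}
Take a Stinespring isometry $V_g$ for each $\Phi_g$, with its own environment.
Let $V=\bigotimes_gV_g$, so that $\Phi^*(A)=V^\dagger AV$. The projections
$\Pi_g=V_gV_g^\dagger$ commute and their product is $VV^\dagger$. Hence
\[
\Phi^*(A^2)-\Phi^*(A)^2=V^\dagger A(1-VV^\dagger)AV\le\sum_gV^\dagger A(1-\Pi_g)AV .
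\]
The operator $E_gA$ acts trivially on $g$ and on its environment, so it commutes
with $\Pi_g$. Since $(1-\Pi_g)V=0$, we get
$(1-\Pi_g)AV=(1-\Pi_g)(\nabla_gA)V$. The term of $g$ is thus at most
$\Phi^*((\nabla_gA)^2)$. The expectation in $\tau$ of the left-hand side is
$\Var_{\Phi\tau}(A)-\Var_\tau(\Phi^*A)$, and the claim follows.
\end{proof}

It remains to relate influence to sensitivity. Let $P$ be the random Pauli
operator applied by the last layer of noise, so that $\cN A=\EE[PAP]$. For a
Hermitian $A$, put
\begin{equation}\label{eq:S}
\mathcal S(A)=\EE\,\|PAP-\cN A\|^2_{\sigma_D}
=\tr\bigl[\sigma_D\bigl(\cN(A^2)-\cN(A)^2\bigr)\bigr].
\end{equation}

\begin{lemma}[Leaving the Circuit]\label{lem:leave}
For every Hermitian $A$, we have $\cI_D(\cN A)\le p^{-k}\,\mathcal S(A)$.
\end{lemma}
\begin{proof}
Write $\sigma=\sigma_D$ and $P=\bigotimes_gP_g$, where $g$ ranges over the gates
of layer $D$. Let $W=PAP-\cN A$ and
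\[
W_g=\EE[W\mid P_g]=P_gB_gP_g-\cN A,\qquad\text{where }B_g=\cN_{g^c}A .
\]
The $P_g$ are independent and $\EE W=0$. So the $W_g$ are pairwise orthogonal for
the form $\EE\langle\cdot,\cdot\rangle_\sigma$, and each of them is orthogonal to
$W-\sum_hW_h$. Therefore $\sum_g\EE\|W_g\|_\sigma^2\le\mathcal S(A)$.

With probability at least $p^k$ all the wires of $g$ are faulty, and in this case
$P_g$ is a uniformly random Pauli operator $U$ on $g$. The mean of $UB_gU$ is
$E_gB_g$, and the mean minimizes the mean square distance. Hence
\[
\EE\|W_g\|_\sigma^2\ge p^k\,\EE\|UB_gU-E_gB_g\|_\sigma^2
=p^k\,\EE\|U(\nabla_gB_g)U\|_\sigma^2
=p^k\,\|\nabla_gB_g\|^2_{E_g\sigma}.
\]
Finally, $\nabla_g\cN A=\cN_g\nabla_gB_g$ and $\cN_gE_g\sigma=E_g\sigma$. So
Lemma~\ref{lem:basic}(a) gives
$\|\nabla_g\cN A\|_{E_g\sigma}\le\|\nabla_gB_g\|_{E_g\sigma}$, and we sum over $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
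Let $C_\ell=4^k(1+K+\dots+K^{\ell-1})$. We show by induction on $\ell$ that
\[
\Var_{\sigma_\ell}(A)\le C_\ell\cdot\cI_\ell(A)\qquad\text{for every Hermitian }A.
\]
By Lemma~\ref{lem:basic}(b), summing over the gates of layer $\ell$ gives
$\sum_g\|\nabla_gA\|^2_{\sigma_\ell}\le4^k\cI_\ell(A)$.
\begin{itemize}
\item
  The state $\sigma_1$ is a product over the gates of layer $1$.
  Lemma~\ref{lem:prod}, applied to the constant channel with output $\sigma_1$,
  gives $\Var_{\sigma_1}(A)\le4^k\cI_1(A)$.
\item
  The channel $\Phi=\cG_{\ell+1}\cN$ is a product over the gates of layer
  $\ell+1$, and maps $\sigma_\ell$ to $\sigma_{\ell+1}$. By Lemma~\ref{lem:prod},
  the induction hypothesis and Lemma~\ref{lem:cross},
  \[
  \Var_{\sigma_{\ell+1}}(A)\le C_\ell\,\cI_\ell(\Phi^*A)+4^k\cI_{\ell+1}(A)
  \le(KC_\ell+4^k)\,\cI_{\ell+1}(A)=C_{\ell+1}\,\cI_{\ell+1}(A).
  \]
\end{itemize}
Since $K\ge2$ and $k\ge2$, we have
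$C_D\,p^{-k}\le2\cdot4^kp^{-k}K^{D-1}\le K^D/p\le\Lambda-1$. Lemma~\ref{lem:leave}
then yields
\[
\Var_{\sigma_D}(\cN A)\le(\Lambda-1)\,\mathcal S(A).
\]
For a readout $x$, we have $A_2-A_1^2=\sum_v(v-A_1)M_v(v-A_1)\ge0$, so that
$0\le\mathcal S(A_1)\le\sens(x)$. The theorem now follows from the identity
$\Var(x)=\sens(x)+\Var_{\sigma_D}(\cN A_1)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Depth Overhead of Fault Tolerance}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
An \emph{implementation} of a task with classical inputs and outputs consists of
a noisy circuit and of one $\{0,1\}$-valued readout for each output bit, on
pairwise disjoint blocks. The input enters only through $\rho_0$, where the state
of each wire depends on at most one input bit. The simulations of~\cite{AB} are
the special case in which inputs are repeated and readouts are majority votes.

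\subsection{Sampling}
Consider the circuit of depth two that prepares $s$ Bell pairs, which are then
measured. Its output is $(a_1,b_1,\dots,a_s,b_s)$, where the $a_j$ are independent
fair bits and $b_j=a_j$.

\begin{theorem}[No Constant Overhead]\label{thm:sampling}
Let $0<\varepsilon\le1/4$. An implementation whose output is within total
variation distance $\varepsilon$ of this distribution has depth
\[
D\ge\frac{\log\bigl(p^2s/(32\,\varepsilon)\bigr)}{2\log K}.
\]
\end{theorem}
\begin{proof}
In the implementation, $\Pr[a_j=1]$ lies between $1/4$ and $3/4$, so
$\Var(a_j)\ge3/16$. Let $f_j=(a_j-b_j)^2$ and $\mu=\sum_j\EE f_j$.
Corollary~\ref{cor:agree} gives $\mu\ge3s/(16\Lambda)$. In the ideal distribution
every $f_j$ vanishes, so Corollary~\ref{cor:accum} gives
$\mu/(\mu+\Lambda)\le\varepsilon$, whence $\mu\le\frac43\varepsilon\Lambda$.
Together these imply $\Lambda^2\ge s/(8\varepsilon)$, and
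$\Lambda^2=4K^{2D}/p^2$.
\end{proof}

The bound has the right order. In particular, the exponential dependence on $D$
in Theorem~\ref{thm:main} is necessary.

\begin{prop}[Tightness]\label{prop:tight}
If $k\ge3$ and $p\le1/10$, this distribution has an implementation with error
$\varepsilon$ and depth $O(\log(s/\varepsilon))$, whose readouts are majority
votes.
\end{prop}
\begin{proof}
Let $w$ be a large power of $3$. It suffices to produce one pair with error
$O(1/w)$ in depth $O(\log w)$, and to take $s$ independent copies. The circuit is
classical, and we write bits as $\pm1$. It has $N=w^{13}$ wires, divided into
$w^3$ groups of $w^{10}$. The \emph{bias} is the average of all the wires.

\emph{Creating a bias.} In each group, a fair bit $\xi$ is copied to all wires
along a ternary tree of depth $10\log_3w$. Since $0.9^{10}\ge1/3$, each copy has
correlation at least $1/w$ with $\xi$. The sum $T$ of the group therefore
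satisfies $\EE|T|\ge w^9$. As $|T|\le w^{10}$, we have $|T|\ge w^9/2$ with
probability at least $1/(2w)$. By the Chernoff bound, at least $w^2/4$ groups
have such a sum, except with probability $e^{-\Omega(w^2)}$. Given the absolute
values of the sums, their signs are independent and fair. By the
Littlewood--Offord lemma~\cite{Erd}, a randomly signed sum of $r$ numbers of
modulus at least $c$ falls in a given open interval of length $2c$ with
probability $O(r^{-1/2})$. Hence the bias has modulus at least $w^{-4}/2$, except
with probability $O(1/w)$.

\emph{Amplifying it.} Each further layer splits the wires into triples uniformly
at random, and replaces each triple by three copies of its majority. Condition
on a configuration with bias $\beta\ge w^{-4}/2$; negative biases are symmetric.
Sampling up to six wires without replacement is within distance $O(1/N)$ of
sampling them with replacement. So the next bias has variance $O(1/N)$ and mean
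\[
(1-p)\,\frac{3\beta-\beta^3}{2}+O(1/N)\ \ge\ 1.2\,\min(\beta,1/2).
\]
By Chebyshev's inequality it is at least $1.1\min(\beta,1/2)$, except with
probability $O(w^{-5})$. After $O(\log w)$ layers the bias thus has modulus at
least $1/2$, except with probability $O(1/w)$ overall.

\emph{Reading it.} Choose two disjoint random blocks of $w$ wires. Both majorities
equal the sign of the bias, except with probability $e^{-\Omega(w)}$. By
averaging, we can fix the triples and the blocks so that the majorities differ
with probability $O(1/w)$. The law of the output is invariant under a global
change of sign, so both common values are equally likely.
\end{proof}

\subsection{Relations}
The distribution above can also be sampled by a classical circuit with coins.
One may therefore ask for a task on which classical and quantum circuits really
differ. Relations provide one. A relation solved with certainty by a classical
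circuit of constant depth is still solved once the coins are fixed. Below a
noise threshold, it then has an implementation of constant depth, with blocks of
logarithmic size~\cite{vN,DO,Pip}. The coins of a quantum circuit cannot be fixed
in this way.

We use the relaxed parity halving problem of Bene Watts, Kothari, Schaeffer and
Tal~\cite{BKST}, on a complete binary tree with $n=2^h-1$ vertices. The input has
a bit $x_v$ for each vertex, and its weight $|x|$ is even. The output has a bit
$y_v$ for each vertex and a bit $d_e$ for each edge. Let $z_v$ be the parity of
the $d_e$ on the \emph{root path} of $v$, that is, the path from the root to $v$.
The output is valid if
\begin{equation}\label{eq:rel}
\sum_vy_v+\sum_vx_vz_v\equiv|x|/2\pmod2 .
\end{equation}
The relation $R_n$ asks for valid outputs on $n$ separate instances.

A quantum circuit of constant depth solves $R_n$ with certainty~\cite{BKST}. It
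prepares $|+\rangle$ at each vertex and measures the parity $d_e$ of each edge,
which leaves the state $(|z\rangle+|\bar z\rangle)/\sqrt2$. It then applies
$\mathrm{diag}(1,i^{x_v})$ at each vertex, creating the relative sign
$(-1)^{|x|/2+\sum_vx_vz_v}$. Measuring in the Hadamard basis gives a string $y$
that satisfies~\eqref{eq:rel}.

\begin{theorem}[Separation]\label{thm:relation}
An implementation that solves $R_n$ with probability at least $1/2$ on every
input, with blocks of at most $n^{1/3}$ wires, has depth $\Omega(\log n)$.
\end{theorem}
\begin{proof}
We combine Corollary~\ref{cor:agree} with the light-cone method
of~\cite{BGK,BKST}. Say that an output bit \emph{sees} the input bits that enter
the backward light cone of its block. It sees at most $L=n^{1/3}k^D$ of them, and
the joint law of a set of output bits depends only on the input bits they see. If
$L>\sqrt n/10$ we are done, so assume otherwise, and let $n$ be large.

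\emph{Three independent vertices.} Fix an instance. Call an ordered pair of
vertices $(u,v)$ \emph{bad} if $u=v$, or if an output bit of the instance sees
both $x_u$ and $x_v$, or if some $d_e$ on the root path of $u$ sees $x_v$. There
are at most $n(1+2L^2+hL)$ bad pairs. A random triple thus contains one with
probability at most $6(1+2L^2+hL)/n<1$. Fix a triple $u_1,u_2,u_3$ that contains
none.

Let $Q_i$ be the path to $u_i$ from the median of the triple. The three paths
have no edge in common. An edge $e\in Q_i$ separates $u_i$ from the other two
vertices, so it lies on the root path of $u_i$ or on the root paths of both the
others. In either case, $d_e$ does not see $x_{u_j}$ for $j\ne i$. Let $Y_i$ be
the set of vertices $v$ such that $y_v$ sees $x_{u_i}$. These three sets are
disjoint; let $Y_0$ consist of the remaining vertices.

\emph{One instance fails.} Fix the inputs of the other instances, and consider the
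four inputs of even weight supported on the triple. For these,
\eqref{eq:rel} reads $\beta_0+\beta_1+\beta_2+\beta_3\equiv|x|/2$, where, modulo $2$,
\[
\beta_0=\sum_{v\in Y_0}y_v,\qquad
\beta_i=\sum_{v\in Y_i}y_v+x_{u_i}\sum_{e\in Q_i}d_e\quad(i=1,2,3).
\]
For each input, these are $\{0,1\}$-valued readouts on disjoint blocks. The law of
$\beta_0$ is the same for the four inputs, and the law of $\beta_i$ depends only
on $x_{u_i}$ for $i\ge1$.

Suppose that on each of the four inputs the instance fails with probability at
most $\delta$, where $\delta<1/(9\Lambda)$. Each $\beta_i$ then equals a readout
on the other three blocks, except with probability $\delta$.
Corollary~\ref{cor:agree} gives $\Var(\beta_i)\le\Lambda\delta$, so $\beta_i$
differs from its more likely value $b_i$ with probability at most
$2\Lambda\delta$. Since $8\Lambda\delta+\delta<1$, there is a valid output in which
all four readouts take their more likely values. Hence
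\[
b_0+b_1(x_{u_1})+b_2(x_{u_2})+b_3(x_{u_3})\equiv|x|/2\pmod2
\]
for each of the inputs $000,110,101,011$. In the sum of these four congruences,
every term on the left occurs an even number of times, while the right side is
$3$. This is a contradiction. So on one of the four inputs the instance fails
with probability at least $1/(9\Lambda)$.

\emph{Failures accumulate.} Give each instance, independently, one of its four
inputs at random. The expected number of failing instances is at least
$n/(36\Lambda)$. Fix an input on which this expectation $\mu$ is at least
$n/(36\Lambda)$. The failure indicators are now readouts on disjoint blocks, so
Corollary~\ref{cor:accum} gives $\mu/(\mu+\Lambda)\le1/2$. Thus
$\Lambda^2\ge n/36$, and $D=\Omega(\log n)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preparing Code States}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
The results so far assume nothing about how a simulation works. We now show that
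in a scheme based on stabilizer codes, the cost is already paid by the time the
first protected qubit appears.

Consider a stabilizer code on a block, with at least one logical qubit. Let
$\Pi_\eta$ be the projection onto syndrome $\eta$. A \emph{decoder} assigns to each
$\eta$ a Hermitian Pauli operator $R_\eta$ with that syndrome. Draw $\eta$ with
probability $\tr(\sigma_D\Pi_\eta)$. Let $P$ be the Pauli operator that the last
layer of noise applies to the block, and let $\eta'$ be the syndrome of $PR_\eta$.
The \emph{logical error rate at step $D$} is the probability $\lambda$ that
$R_{\eta'}PR_\eta$ is a nontrivial logical operator. In words, it is the
probability that this one layer of noise acts nontrivially on the decoded qubits.

\begin{theorem}[Logical Error Rate]\label{thm:memory}
For every noisy circuit of depth $D$, every such code and every decoder,
$\lambda\ge1/(8\Lambda)$.
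\end{theorem}
\begin{proof}
Let $\bar X$ and $\bar Z$ be anticommuting Hermitian logical Pauli operators. For
$B\in\{\bar X,\bar Z\}$, put $\widetilde B=\sum_\eta\Pi_\eta R_\eta BR_\eta$. This
defines two anticommuting Hermitian involutions. The squares of their expectations
in $\rho_D$ add up to at most $1$, so their variances add up to at least $1$.

On the other hand,
$P\widetilde BP=\sum_\eta\Pi_\eta PR_{\eta'}BR_{\eta'}P$. The term of $\eta$ is the
same as in $\widetilde B$ if $R_{\eta'}PR_\eta$ commutes with $B$, and is its
opposite otherwise. By~\eqref{eq:S}, the measurement of $\widetilde B$ thus has
sensitivity
\[
\mathcal S(\widetilde B)\le\EE\,\|P\widetilde BP-\widetilde B\|^2_{\sigma_D}\le4\lambda .
\]
Theorem~\ref{thm:main} gives $1\le8\Lambda\lambda$.
\end{proof}

Letting $p$ tend to zero turns this into a statement about worst-case faults.
Here a \emph{fault} is a Pauli operator on one wire after one layer. Say that the
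block is \emph{within distance $e$ of the code} if its state is supported on the
span of the code states hit by Pauli errors of weight at most $e$. For a code of
distance $d$, call a circuit a \emph{$t$-tolerant preparation} if, for every
$r\le t$, any $r$ faults leave the block within a distance smaller than
$d/2-(t-r)$ of the code. This includes the usual requirement~\cite{AGP}, in which
$d=2t+1$ and $r$ faults leave the block within distance $r$. We do not even ask
that a particular logical state be prepared.

\begin{corollary}[Linear Depth]\label{cor:faults}
A $t$-tolerant preparation has depth $D\ge t/(k-1)$.
\end{corollary}
\begin{proof}
Run the circuit with noise rate $p$, and take each $R_\eta$ of minimum weight.
Suppose that at most $t$ faults occur, $r$ of them before the last layer of noise.
Then $R_\eta$ has weight smaller than $d/2-(t-r)$, and $P$ has weight at most
$t-r$. So $PR_\eta$ has weight smaller than $d/2$, and by minimality so does
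$R_{\eta'}$. Their product has weight smaller than $d$, and cannot be a nontrivial
logical operator. Therefore $\lambda$ is at most the probability of more than $t$
faults, and Theorem~\ref{thm:memory} gives
\[
(NDp)^{t+1}\ \ge\ \lambda\ \ge\ \frac{p^{(k-1)D+1}}{16\,(k4^k)^D}.
\]
The circuit does not depend on $p$. Letting $p\to0$, we get $t+1\le(k-1)D+1$.
\end{proof}

The right-hand side of the last inequality is the number of tokens in
Section~\ref{sec:tokens}.

%%%%%%%%%%%%%%%%%%%%
\section{Discussion}
%%%%%%%%%%%%%%%%%%%%
\paragraph{Noiseless Classical Control.}
With a perfect classical computer on the side, code states can be prepared
fault-tolerantly in constant quantum depth~\cite{BGKT,BL}. One might hope to
remove that computer by applying von Neumann's method to it, at a constant factor
in its depth. But the method needs consistent copies of its inputs, whereas a
measurement outcome is a single random bit. Producing the copies is an agreement
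problem. By Theorem~\ref{thm:memory}, however the classical processing is
organized, a logical error rate $\lambda$ costs total depth
$\Omega(\log(1/\lambda))$ once this processing is noisy.

\paragraph{The Hypotheses.}
The blocks must be disjoint, since two decoders that read the same wire agree for
free. This is why there is no conflict with the noisy shallow circuits
of~\cite{BGKT}, where the same syndrome bits help to decode several outputs. The
initial state must be a product, since a random bit encoded beforehand already
solves the agreement problem. Postselection is not covered. The restriction to
qubits is inessential: in dimension $q$, one uses the $q^2$ generalized Pauli
operators and replaces $4^k$ by $q^{2k}$ in Theorem~\ref{thm:main}.

%%%%%%%%%%%%%%%%%%%%%
\section{Conclusions}
%%%%%%%%%%%%%%%%%%%%%
Quantum fault tolerance has a start-up cost that deterministic classical
computation does not have. A noisy circuit needs $\Omega(\log(1/\varepsilon))$
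layers before it can hold a random bit, and hence a qubit, with error
$\varepsilon$. This excludes a constant depth overhead in the model of Aharonov
and Ben-Or, and it makes fault-tolerant preparation take time linear in the
number of faults tolerated.

Our method does not go beyond this additive term. Once the depth exceeds a
multiple of $\log(s/\varepsilon)$, the constant $\Lambda$ is too large to
constrain anything, so we obtain no lower bound on the cost of each further
logical layer.

\begin{thebibliography}{99}
\bibitem{AB} D.~Aharonov and M.~Ben-Or. Fault-tolerant quantum computation with
constant error. In \emph{STOC}, 1997. arXiv:quant-ph/9611025.
\bibitem{AGP} P.~Aliferis, D.~Gottesman, and J.~Preskill. Quantum accuracy
threshold for concatenated distance-3 codes. \emph{Quantum Inf. Comput.}, 6, 2006.
\bibitem{ABN} A.~Anshu, N.~P. Breuckmann, and Q.~T. Nguyen. Circuit-to-Hamiltonian
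from tensor networks and fault tolerance. In \emph{STOC}, 2024. arXiv:2309.16475.
\bibitem{BE} D.~Bakry and M.~\'Emery. Diffusions hypercontractives. In
\emph{S\'eminaire de Probabilit\'es XIX}, 1985.
\bibitem{BFS} N.~Baspin, O.~Fawzi, and A.~Shayeghi. A lower bound on the overhead
of quantum error correction in low dimensions. arXiv:2302.04317, 2023.
\bibitem{BKST} A.~Bene~Watts, R.~Kothari, L.~Schaeffer, and A.~Tal. Exponential
separation between shallow quantum circuits and unbounded fan-in shallow classical
circuits. In \emph{STOC}, 2019.
\bibitem{BL} T.~Bergamaschi and Y.~Liu. On fault tolerant single-shot logical state
preparation and robust long-range entanglement. arXiv:2411.04405, 2024.
\bibitem{BHT} K.~Bharti, T.~Haug, and A.~Tanggara. Fault-tolerant quantum
computation cannot be achieved with constant spacetime overhead. arXiv:2608.26272, 2026.
\bibitem{BGK} S.~Bravyi, D.~Gosset, and R.~K\"onig. Quantum advantage with shallow
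circuits. \emph{Science}, 362, 2018.
\bibitem{BGKT} S.~Bravyi, D.~Gosset, R.~K\"onig, and M.~Tomamichel. Quantum
advantage with noisy shallow circuits. \emph{Nature Physics}, 16, 2020.
\bibitem{BHV} S.~Bravyi, M.~B. Hastings, and F.~Verstraete. Lieb--Robinson bounds
and the generation of correlations and topological quantum order.
\emph{Phys. Rev. Lett.}, 97, 2006.
\bibitem{CMS} B.~Chor, M.~Merritt, and D.~B. Shmoys. Simple constant-time consensus
protocols in realistic failure models. \emph{J. ACM}, 36, 1989.
\bibitem{DMRF} G.~De~Palma, M.~Marvian, C.~Rouz\'e, and D.~Stilck~Fran\c{c}a.
Limitations of variational quantum algorithms: a quantum optimal transport
approach. \emph{PRX Quantum}, 4, 2023. arXiv:2204.03455.
\bibitem{DO} R.~L. Dobrushin and S.~I. Ortyukov. Upper bound on the redundancy of
self-correcting arrangements of unreliable functional elements.
\emph{Probl. Inf. Transm.}, 13, 1977.
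\bibitem{ES} B.~Efron and C.~Stein. The jackknife estimate of variance.
\emph{Ann. Statist.}, 9, 1981.
\bibitem{Erd} P.~Erd\H{o}s. On a lemma of Littlewood and Offord.
\emph{Bull. Amer. Math. Soc.}, 51, 1945.
\bibitem{Fac} Factoring on noisy quantum computers without mid-circuit fresh
qubits. Preprint, arXiv:2612.27326, 2026.
\bibitem{FMS} O.~Fawzi, A.~M\"uller-Hermes, and A.~Shayeghi. A lower bound on the
space overhead of fault-tolerant quantum computation. In \emph{ITCS}, 2022.
arXiv:2202.00119.
\bibitem{FL} M.~J. Fischer and N.~A. Lynch. A lower bound for the time to assure
interactive consistency. \emph{Inf. Process. Lett.}, 14, 1982.
\bibitem{MO} E.~Mossel and R.~O'Donnell. Coin flipping from a cosmic source: on
error correction of truly random bits. \emph{Random Struct. Algorithms}, 26, 2005.
\bibitem{NRG} J.~Nelson, J.~Rajakumar, and M.~J. Gullans. Limitations of noisy
geometrically local quantum circuits. arXiv:2510.06346, 2025.
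\bibitem{NP} Q.~T. Nguyen and C.~A. Pattison. Quantum fault tolerance with
constant-space and logarithmic-time overheads. arXiv:2411.03632, 2024.
\bibitem{Pip} N.~Pippenger. On networks of noisy gates. In \emph{FOCS}, 1985.
\bibitem{vN} J.~von Neumann. Probabilistic logics and the synthesis of reliable
organisms from unreliable components. In \emph{Automata Studies}, 1956.
\bibitem{Wit} H.~S. Witsenhausen. On sequences of pairs of dependent random
variables. \emph{SIAM J. Appl. Math.}, 28, 1975.
\end{thebibliography}

\end{document}
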